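\documentclass[aps,prl,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\begin{document}
\title{Finite range repulsion and stable ferromagnetism of a Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that in two and more dimensions an isotropic Fermi gas with a bounded, finite range repulsion in singlet pairs has the fully polarized Fermi sea as its exact ground state, once the range and the height of the potential exceed fixed multiples of $1/k_F$ and $\varepsilon_F$. Transverse inhomogeneous deviations of magnetization from this state remain small at all times. The same argument gives metallic ferromagnetism in a Hubbard model with finite repulsion, finite band gap and a single partly filled band.
\end{abstract}

\maketitle

{\it Introduction.}

Stoner's explanation of itinerant ferromagnetism \cite{Stoner} compares the repulsion that fermions avoid by aligning their spins with the kinetic energy they pay for it. The comparison is made in mean field. The Fermi liquid theory of a ferromagnet \cite{AD} and the hydrodynamics of spin waves \cite{HH} take the ordered state for granted. Its stability was questioned by Mineev \cite{Mineev}. For a weakly polarized isotropic ferromagnet he obtained from the kinetic equation the spectrum $\omega=(D''-iD')k^2$ with $D'<0$, that is, growing transverse deviations. He concluded that strong short range repulsion does not make a Fermi gas ferromagnetic.

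Other evidence on this question is divided. A dilute repulsive gas is almost unpolarized \cite{LSS}. Saturated ferromagnetism is excluded for zero range repulsion \cite{BZ}, and a variational calculation finds it unstable for a separable $s$-wave repulsion \cite{CZ}. Monte Carlo studies do find ferromagnetism \cite{Pilati}, in a recent two dimensional study only when the interaction has a sufficient range \cite{LPC}. We know of no proof that a repulsive gas with parabolic spectrum is ferromagnetic in dimension $d\ge2$.

Proofs exist on lattices. Most of them concern insulators or a single hole \cite{Nagaoka,MT,KSV}, or rely on one dimensional motion \cite{oneD}. Closest to the present work are the two Hubbard models of Tanaka and Tasaki in $d\ge2$. Both require infinite repulsion and an infinite band gap. The first \cite{TT07} has two occupied bands. The second \cite{TT16} has one, but its carrier density vanishes in the thermodynamic limit, and the case of finite density was left open.

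Here we prove the existence and the transverse stability of the ferromagnetic state in an isotropic continuum gas. We also remove all three restrictions on the lattice.

\bigskip
{\it Ground state energy approach.}
Consider $N$ fermions of spin $1/2$ in a periodic cube of side $L$ in dimension $d\ge2$, with
\begin{equation}
H=\sum_i\frac{p_i^2}{2m}+V,\qquad
V=\sum_{i<j}v(|x_i-x_j|)\,\frac{1-\boldsymbol\sigma_i\cdot\boldsymbol\sigma_j}{4},
\end{equation}
where $v\ge0$ is bounded and $\hbar=1$. The last factor projects on the singlet. By the Pauli principle $V$ is the same as a spin independent repulsion in the even partial waves. For $v\propto\delta(x)$ it is Stoner's interaction.

Let $E_0$, $k_F$ and $\varepsilon_F$ be the energy, the Fermi momentum and the Fermi energy of $N$ free fermions with parallel spins. Put $\xi=k^2/2m-\varepsilon_F$, $\xi_\pm=\max(\pm\xi,0)$ and $n_k=n_{k\uparrow}+n_{k\downarrow}$. Then
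\begin{equation}
H-E_0=\sum_k\xi_+n_k+\sum_k\xi_-(1-n_k)+V.
\label{split}
\end{equation}
We write $c(f)$ for the spinor of annihilation operators of an orbital $f$, and $n(f)=c^\dagger(f)c(f)$. A function $\varphi(k)$ defines the orbital $\check\varphi(x)=L^{-d}\sum_k\varphi(k)e^{ikx}$.

To define a local magnetization, choose the unit of length so that $L$ is a power of two and $10\sqrt d\le k_F<20\sqrt d$. Let $\hat h(k)\ge0$ be smooth, equal to one for $|k|_\infty\le2\pi/3$ and to zero for $|k|_\infty\ge4\pi/3$, with $\sum_{n\in\mathbb Z^d}\hat h(k+2\pi n)^2=1$ \cite{Meyer}. The corresponding orbital $h$ lies deep in the Fermi sea, and its integer translates are orthonormal. Let $\mathbf S(x)$ be the spin in the translate $h_x$. The Heisenberg exchange energy of this field is
\begin{equation}
W=\sum_{i=1}^d\int dx\,\Big[\tfrac14-\mathbf S(x)\cdot\mathbf S(x+\mathbf e_i)\Big]\ge0 .
\end{equation}

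{\bf Theorem 1.} {\it There are positive constants $R_*,v_*,J$, depending only on $d$, with the following property. If $v(r)\ge v_*\varepsilon_F$ for $r\le R=R_*/k_F$, and $L\ge2R$, then
\begin{equation}
H-E_0\ \ge\ \sum_k\xi_+n_k+\tfrac12V+J\varepsilon_FW .
\label{main}
\end{equation}
The ground states are exactly the fully polarized Fermi seas, that is, the states of spin $N/2$ and kinetic energy $E_0$.}

Transverse stability follows from (\ref{main}). Let $v$ have finite range. Take the polarized sea, of density $\rho$, and rotate each spin about a transverse axis by an angle $\alpha(x)$. The kinetic energy rises by $(\rho/8m)\int|\nabla\alpha|^2$. A pair acquires the singlet weight $\frac12\sin^2[(\alpha(x)-\alpha(y))/2]$, and the pair density is at most $\rho^2$. So the excess energy is at most $C\int|\nabla\alpha|^2$, and it is conserved.

The difference of two spins has no matrix elements within their triplet, while the integrand of $W$ is at least $1/4$ outside the triplet. Hence at every time $t$
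\begin{equation}
\sum_i\int dx\,\big|\langle\mathbf S(x+\mathbf e_i)-\mathbf S(x)\rangle_t\big|^2\le C\langle W\rangle_t\le C'\int dx\,|\nabla\alpha|^2,
\label{stab}
\end{equation}
uniformly in $L$. A long wave of initial amplitude $\alpha_0$ never exceeds a fixed multiple of $\alpha_0$. This excludes $D'<0$.

For the lattice result we use the decoration of Ref.~\cite{TT16} with longer links. Take a periodic cubic lattice. For every pair $x,y$ with $0<|x-y|\le R$, ordered once and for all, add two sites $(xy)_\pm$. The normalized orbital $a_x$ has amplitude $\alpha_R>0$ on $x$ and on both added sites of every link that ends at $x$, except that the amplitude on $(yx)_-$ is $-\alpha_R$. These orbitals are orthonormal. Put
\begin{equation}
H=-t\sum_{\langle xy\rangle}\big[c^\dagger(a_x)c(a_y)+{\rm h.c.}\big]+\Delta N_\perp+U\sum_zn_{z\uparrow}n_{z\downarrow},
\qquad N_\perp=\sum_zn_z-\sum_xn(a_x),
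\label{hub}
\end{equation}
where $t>0$ and $z$ runs over all sites. This is a Hubbard model with spin independent hopping of finite range. It has the band $-2t\sum_i\cos k_i$, and all other bands lie at energy $\Delta$.

{\bf Theorem 2.} {\it Let $d\ge2$, and let $I$ be a closed interval inside the dispersive band that contains no van Hove energy. There are finite $R$ and $C$ such that the following holds for $U,\Delta\ge Ct$ and all large sides $L=2^j$. If the Fermi level of $N$ polarized fermions lies in $I$, the ground states of (\ref{hub}) are exactly the fully polarized Fermi seas of that band.}

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
&$U$ and band gap&Occupied bands&Carrier density\\
\hline
Ref.~\cite{TT07}&infinite&two&finite\\
Ref.~\cite{TT16}&infinite&one&vanishing\\
Theorem 2&finite&one&finite\\
\hline
\end{tabular}
\end{center}

As in Refs.~\cite{MT,KSV}, we need a lower bound on $H$ that is exact on the polarized state. Only the second sum in (\ref{split}) can be negative. If all spins followed a classical texture, the Berezin--Li--Yau argument \cite{BLY} would give $n_k\le1$. The main step is a quantum substitute for this bound near the Fermi surface.

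\bigskip
{\it Spin-fermion approach.}
Each site of the torus $\mathbb Z^d/L\mathbb Z^d$, with $L$ a power of two, carries a fermion spinor $c_x$ and a separate spin $\mathbf s_x$ of size $1/2$. The operator $P_{lj}$ exchanges spins $l$ and $j$. The matrix $P_l=\frac12+\boldsymbol\sigma\cdot\mathbf s_l$, with entries $(P_l)_{\sigma\rho}=|\rho\rangle\langle\sigma|_l$, exchanges spin $l$ with a spinor index. In both cases $Q=1-P$ is twice the singlet projector. Thus $Q^2=2Q$, and $Q_lP_j=P_jQ_{lj}$ for $l\ne j$.

Let $\Psi$ be a unit vector with translation invariant expectation values. It may be the purification of a mixed state. Its misalignment per site is
\begin{equation}
w=\langle c_0^\dagger Q_0c_0\rangle+\sum_i\langle Q_{0\mathbf e_i}\rangle .
\end{equation}
Norms of spinors include the sum over components. Writing $P_{lj}$ as a product of neighbouring exchanges (compare \cite{CGS}) and using $Q_j=P_{lj}Q_lP_{lj}$, we get
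\begin{equation}
\|Q_{lj}\Psi\|\le C|l-j|\sqrt w,\qquad
\|Q_jc(f)\Psi\|\le\|Q_lc(f)\Psi\|+C\|f\|\,|l-j|\sqrt w .
\label{path}
\end{equation}
In particular $\|Q_0c(f)\Psi\|\le C\sqrt w\sum_x(1+|x|)|f(x)|$. We call this the crude bound.

Let $\Sigma$ be a subset of the Brillouin zone whose $r$-neighbourhood has volume at most $Cr$, such as a piece of a Fermi surface. Let $\lambda$ be a power of two with $1\le\lambda\le L$. A real function $\varphi$ of the lattice momenta is a {\it shell function of scale} $\lambda$ if it vanishes farther than $C/\lambda$ from $\Sigma$ and its difference quotients of each order $j\ge0$ are bounded by $C_j\lambda^j$. Constants in this section depend only on $d$ and on these data. Counting momenta and using Parseval's identity gives, for every $M$,
\begin{equation}
|\check\varphi(x)|\le C/\lambda,\qquad\sum_x(1+|x|/\lambda)^M|\check\varphi(x)|^2\le C_M/\lambda .
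\label{decay}
\end{equation}

{\bf Proposition.} {\it For $d\ge2$ and a shell function of scale $\lambda$,}
\begin{equation}
L^{-d}\sum_k\varphi(k)^2\big(\langle n_k\rangle-1\big)\le C\lambda^{99/100}\,w .
\label{shell}
\end{equation}

This shell will enter the energy with weight $1/\lambda$. An exponent below one is therefore what makes the sum over scales converge.

We need two auxiliary functions. The shell function $\theta_\ell$ of scale $\ell$ satisfies $0\le\theta_\ell\le1$, equals one within $2/\ell$ of $\Sigma$ and vanishes beyond $4/\ell$. The kernel $\kappa_\ell$ is the periodization of $\ell^{-d}\kappa(x/\ell)$, where $\kappa\ge0$ is a Schwartz function of integral one with Fourier transform supported in the unit ball. By Poisson summation, $\ell'^d\kappa_\ell$ sums to one over any translate of the sublattice $\ell'\mathbb Z^d$, for every power of two $\ell'\le\ell$.

{\bf Lemma 1.} {\it For a shell function of scale $\lambda$, $\|Q_xc(\check\varphi)\Psi\|\le C(1+|x|/\lambda)\sqrt{\lambda w}$.}

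{\it Proof.} By (\ref{path}) and (\ref{decay}) it suffices to bound $p(\varphi)=\|Q_0c(\check\varphi)\Psi\|$. Fix a power of two $B\ge16$ such that $\varphi$ vanishes beyond $B/\lambda$. For $\lambda<B$ use the crude bound. Otherwise put $\ell=\lambda/B$ and $f_l(x)=\kappa_\ell(x-l)\check\varphi(x)$, and split
\[
c(\check\varphi)=T+A,\qquad T=\sum_lP_lc(f_l),\qquad A=\sum_lQ_lc(f_l).
\]
For $l\ne0$ we have $\|Q_0P_lc(f_l)\Psi\|=\|c(f_l)Q_{0l}\Psi\|\le C\|f_l\||l|\sqrt w$. By (\ref{decay}), $\|f_l\|\le C\lambda^{-d-1/2}(1+|l|/\lambda)^{-d-2}$. The term $l=0$ is at most $C\sqrt w$ by the crude bound. Hence $\|Q_0T\Psi\|\le C\sqrt{\lambda w}$.

The function $\theta_\ell$ equals one on the momenta of $f_l$. So $A=\sum_x\check\varphi(x)^*Y_x$, where $Y_x=\sum_l\kappa_\ell(x-l)Q_l\,c(\check\theta_\ell(\cdot-x))$. The positive definite kernel $\langle Y_x^\dagger Y_y\rangle$ depends only on $x-y$. Parseval's identity and (\ref{path}) then give
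\[
\|A\Psi\|\le\|\varphi\|_\infty\|Y_0\Psi\|\le\|\varphi\|_\infty\big[p(\theta_\ell)+C\sqrt{\ell w}\,\big].
\]
Thus $p(\varphi)\le2\|\varphi\|_\infty p(\theta_\ell)+C\sqrt{\lambda w}$. For $\varphi=\theta_\lambda$ this implies $p(\theta_\lambda)/\sqrt\lambda\le\frac12p(\theta_\ell)/\sqrt\ell+C\sqrt w$. Iteration proves the claim for $\theta_\lambda$, and one more step proves it for $\varphi$. $\square$

The next lemma will exploit the large number of patches on a Fermi surface, in the spirit of mean field bounds such as \cite{BH}.

{\bf Lemma 2.} {\it Let $X=(X_{\mu\nu})$ be a self-adjoint $n\times n$ matrix of bounded operators whose mutual commutators have norm at most $\gamma$. If the matrix $(X_{\nu\mu})$ is nonnegative, then $X\ge-Cn^{5/2}\sqrt\gamma$.}

{\it Proof.} Suppose the bottom of the spectrum of $X$ is $-\tau<0$. Fix a smooth $f$ supported in $[-2,-\frac12]$ with $0\le f\le1$ and $f(-1)=1$. Put $F=f(X/\tau)$ and $Y=XF$. Writing these functions of $X$ as Fourier integrals gives, for any $Z$,
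\[
\|[F,Z]\|\le C\tau^{-1}\|[X,Z]\|,\qquad\|[Y,Z]\|\le C\|[X,Z]\|.
\]
The norm of a matrix is at most $n$ times the largest norm of an entry. Hence $\|[F_{\alpha\beta},X_{\mu\nu}]\|\le Cn\gamma/\tau$, and then $\|[Y_{\mu\nu},F_{\alpha\beta}]\|\le Cn^2\gamma/\tau$. Two reorderings give
\[
\sum_\alpha(FY)_{\alpha\alpha}=\sum_{\alpha\mu}Y_{\mu\alpha}F_{\alpha\mu}+O(n^4\gamma/\tau)
=\sum_{\alpha\mu\nu}(F_{\alpha\nu})^\dagger X_{\mu\nu}F_{\alpha\mu}+O(n^4\gamma/\tau).
\]
The last sum is nonnegative by hypothesis. But $FY\le0$ and $\|FY\|\ge\tau$, so the left side is nonpositive and has norm at least $\tau/n$. Hence $\tau^2\le Cn^5\gamma$. $\square$

{\it Proof of the Proposition.} The inequality $n(g)-\|g\|^2\le c^\dagger(g)Q_0c(g)$ is checked separately on the empty, singly and doubly occupied orbital. With Lemma 1 it proves (\ref{shell}) for bounded $\lambda$. So let $\lambda$ be large.

Let $\Lambda$ be the largest power of two not exceeding $\lambda^{1/50}$, and put $\ell=\lambda/\Lambda$, $\ell'=\lambda/\Lambda^2$. From now on $l$ and $j$ run over $\mathbf e_1+\ell'\mathbb Z^d$, which does not contain the origin. Put $\chi=\ell'^d\kappa_\ell$. Then $\sum_l\chi(x-l)=1$ and $0\le\chi\le C\Lambda^{-d}$.

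A smooth partition of unity gives $\varphi^2=\sum_a\varphi_a^2$ with at most $C\lambda^{d-1}$ patches $\varphi_a$, supported in cubes of side $4\pi/\lambda$ with bounded overlap. Put $g_a=\check\varphi_a$ and $f_{al}(x)=\chi(x-l)g_a(x)$. Summation by parts gives
\begin{equation}
|g_a(x)|\le C_M\lambda^{-d}(1+|x|/\lambda)^{-M},\qquad
\|f_{al}\|\le C_M\lambda^{-d/2}(1+|l|/\lambda)^{-M}.
\label{packets}
\end{equation}
The left side of (\ref{shell}) equals $\sum_a[\langle n(g_a)\rangle-\|g_a\|^2]$. Define
\[
o_{lj}=\sum_a(f_{al},f_{aj})\ge0,\qquad o_l=\sum_jo_{lj},\qquad G=\sum_lo_l\langle Q_{0l}\rangle .
\]
Then $\sum_lo_l=\sum_a\|g_a\|^2$ and $o_{ll}\le C\Lambda^{-d}o_l$. Also $G\le C\lambda w$, by (\ref{path}) and (\ref{packets}).

Split $c(g_a)=T_a+A_a$ with $T_a=\sum_lP_lc(f_{al})$ and $A_a=\sum_lQ_lc(f_{al})$. Dropping $-A_a^\dagger A_a$ and inserting $1=P_0+Q_0$, we have
\begin{equation}
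n(g_a)\le\big[c^\dagger(g_a)A_a+{\rm h.c.}\big]+T_a^\dagger P_0T_a+T_a^\dagger Q_0T_a .
\label{three}
\end{equation}
We show that the first term is small and that $G$ cancels between the other two.

(i) In each term of $\sum_a\langle c^\dagger(g_a)A_a\rangle$ translate $l$ to the origin. The result is $\sum_g\langle c^\dagger(g)Q_0c(\chi g)\rangle$, where $g$ runs over the functions $g_a(\cdot+l)$. The patches are narrower than $2\pi/\ell'$, so $\sum_g|g\rangle\langle g|=\ell'^{-d}\varphi^2$. Let $\varphi,\theta_\ell$ act by multiplication in momentum and $\kappa_\ell$ by multiplication in position. Then
\[
\sum_g|g\rangle\langle\chi g|=\varphi^2\kappa_\ell\theta_\ell,\qquad
\sum_g|\chi g\rangle\langle\chi g|=\ell'^d\theta_\ell\kappa_\ell\varphi^2\kappa_\ell\theta_\ell\le C\theta_\ell\kappa_\ell\theta_\ell .
\]
Our sum therefore equals $\sum_x\kappa_\ell(x)\langle c^\dagger(\varphi^2\delta_x)Q_0c(\theta_\ell\delta_x)\rangle$. Apply the Schwarz inequality and Lemma 1 for $\varphi^2$ and $\theta_\ell$, and treat the second relation in the same way. This gives
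\begin{equation}
\Big|\sum_a\langle c^\dagger(g_a)A_a\rangle\Big|\le C\sqrt{\lambda\ell}\,w,\qquad
\sum_{a,l}\langle c^\dagger(f_{al})Q_lc(f_{al})\rangle\le C\ell w .
\label{first}
\end{equation}

(ii) The operator $T_a$ does not involve spin $0$, so $\sum_{\sigma\sigma'}T_{a\sigma}T^\dagger_{a\sigma'}|\sigma\rangle\langle\sigma'|_0\ge0$. As in the anticommutator conditions of density matrix theory \cite{Erdahl}, it follows that
\[
T_a^\dagger P_0T_a\le\sum_{\sigma\sigma'}\{T_{a\sigma},T^\dagger_{a\sigma'}\}\,|\sigma\rangle\langle\sigma'|_0 .
\]
A pair $l\ne j$ contributes $(f_{al},f_{aj})$ times a cyclic permutation of the spins $0,l,j$. The pair $j,l$ gives the inverse permutation. Three spins $1/2$ cannot be antisymmetrized, so the two cycles add up to $2-Q_{0l}-Q_{0j}-Q_{lj}$. For $l=j$ the two orders in the anticommutator give $\|f_{al}\|^2-c^\dagger(f_{al})P_lc(f_{al})$ and $n(f_{al})P_{0l}$. The right side is thus
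\[
\sum_{l\ne j}(f_{al},f_{aj})\big(1-Q_{0l}-\tfrac12Q_{lj}\big)
+\sum_l\big[\|f_{al}\|^2+c^\dagger(f_{al})Q_lc(f_{al})-n(f_{al})Q_{0l}\big].
\]
Drop the nonpositive terms containing $Q_{lj}$ and $n(f_{al})$, and use (\ref{first}):
\begin{equation}
\sum_a\langle T_a^\dagger P_0T_a\rangle\le\sum_a\|g_a\|^2-G+C\lambda w/\Lambda .
\label{second}
\end{equation}

(iii) Put $\Phi_l=Q_{0l}\Psi$, so that $\|\Phi_l\|^2=2\langle Q_{0l}\rangle$. Then
\[
2\langle T_a^\dagger Q_0T_a\rangle=\Big\|\sum_lP_lc(f_{al})\Phi_l\Big\|^2 .
\]
By (\ref{path}) and (\ref{packets}), the part of this vector with $|l|>\lambda\Lambda$ has norm at most $C_M\lambda^{1-d/2}\Lambda^{3d+1-M}\sqrt w$. For large $M$ the squares of these norms sum over $a$ to at most $C\lambda w/\Lambda^2$.

In the remaining part the index $\mu=(l,\rho)$ takes $n\le C\Lambda^{3d}$ values. Its component $\sigma$ is $\sum_\mu c_{a\mu}\Phi^\sigma_\mu$, where $c_{a\mu}=c_\rho(f_{al})$ and $\Phi^\sigma_\mu=(P_l)_{\sigma\rho}\Phi_l$. The anticommutation rules give
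\begin{equation}
\sum_{a,\sigma}\Big\|\sum_\mu c_{a\mu}\Phi^\sigma_\mu\Big\|^2
=\sum_{lj\sigma\rho}o_{lj}(\Phi^\sigma_{l\rho},\Phi^\sigma_{j\rho})-\sum_{\sigma\mu\nu}(\Phi^\sigma_\mu,X_{\mu\nu}\Phi^\sigma_\nu),
\qquad X_{\mu\nu}=\sum_ac_{a\nu}c^\dagger_{a\mu}.
\label{car}
\end{equation}
The operator $\sum_{\sigma\rho}[(P_l)_{\sigma\rho}]^\dagger(P_j)_{\sigma\rho}$ equals $P_{lj}$ for $l\ne j$ and $2$ for $l=j$. So the first sum is at most $\sum_l(o_l+o_{ll})\|\Phi_l\|^2\le2G(1+C\Lambda^{-d})$.

The matrix $(X_{\nu\mu})$ is nonnegative. Contributions to $X$ from patches more than $C/\ell$ apart involve disjoint momenta and commute. Each patch has at most $C\Lambda^d$ closer neighbours. Hence Lemma 2 applies with $\gamma=C\lambda^{d-1}\Lambda^d\lambda^{-2d}$, and the last term of (\ref{car}), with its sign, is at most
\[
Cn^{5/2}\sqrt\gamma\;n(\lambda\Lambda)^2w\le C\Lambda^{11d+2}\lambda^{1-(d-1)/2}w\le C\lambda w/\Lambda .
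\]
The last step uses $(11d+3)/50\le(d-1)/2$, which holds for $d\ge2$. Combining the two parts by the triangle inequality,
\begin{equation}
\sum_a\langle T_a^\dagger Q_0T_a\rangle\le G+C\lambda w/\Lambda .
\label{third}
\end{equation}
Inserting (\ref{first}), (\ref{second}) and (\ref{third}) into (\ref{three}) gives the bound $C\lambda\Lambda^{-1/2}w$, which implies (\ref{shell}). $\square$

\bigskip
{\it Application to the Fermi gas.}
The localized spins will be supplied by the orbitals $h_x$. Put $2m=1$. Both sides of (\ref{main}) are translation invariant, so we may average the state over all translations and purify it. All constants below are uniform for $k_F$ in the chosen interval.

Singlet pairs are annihilated by
\[
b(f,g)=c_\downarrow(f)c_\uparrow(g)-c_\uparrow(f)c_\downarrow(g)=b(g,f).
\]
With point arguments, $V=\frac14\iint v(|y-z|)\,b^\dagger(y,z)b(y,z)\,dy\,dz$. Define
\begin{equation}
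u=\int_{|z|\le R}\|b(0,z)\Psi\|^2dz\le\frac{4\langle V\rangle}{v_*\varepsilon_FL^d},\qquad
\zeta=\big\langle(1-n(h))^2\big\rangle .
\label{u}
\end{equation}
Thus $\zeta$ is the probability that $h$ is not singly occupied.

{\bf Lemma 3.} {\it Let $f$ and $g$ have fixed smooth Fourier transforms of compact support. For all large $R$, $\|b(f,g)\Psi\|^2\le C_{f,g}(u+\zeta/R^2)$. If $u=\zeta=0$, every singlet amplitude vanishes.}

{\it Proof.} Direct expansion shows that the three cyclic permutations of $f_1,f_2,h$ in $b(f_1,f_2)c(h)$ sum to zero. Also
\[
b=b\,(1-n(h))+n(h)\,b+[b,n(h)],\qquad
[b(f_1,f_2),n(h)]=(f_1,h)\,b(h,f_2)+(f_2,h)\,b(f_1,h).
\]
For unit vectors $f_1,f_2$ these identities give
\begin{equation}
\|b(f_1,f_2)\Psi\|\le3\|b(f_1,h)\Psi\|+3\|b(f_2,h)\Psi\|+2\sqrt\zeta .
\label{chain}
\end{equation}
Let $\beta(r)\le2$ be the supremum of the left side over unit vectors supported in unit cubes whose centres are at most $r$ apart. By the Schwarz inequality, $\beta(r)\le\sqrt u$ for $r\le R-\sqrt d$.

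In (\ref{chain}) centre $h$ midway between the two cubes, and cut it into unit cubes labelled by $j\in\mathbb Z^d$. The norms $\gamma_j$ of the pieces decrease faster than any power, and
\[
\beta(r)\le6\sum_j\gamma_j\,\beta(r/2+|j|+1)+2\sqrt\zeta .
\]
Choose $s$ so that $6\cdot2^{-s}\sum_j\gamma_j\le1/4$. By dominated convergence there is $r_0$ such that $6\sum_j\gamma_j(2+r/2+|j|)^s\le\frac12(1+r)^s$ for $r\ge r_0$. If $R\ge r_0+\sqrt d$, the finite number $\beta_*=\sup_r\beta(r)(1+r)^{-s}$ obeys $\beta_*\le\max(\sqrt u,\beta_*/2+2\sqrt\zeta)$. Hence
\[
\beta(r)\le(1+r)^s\big(\sqrt u+4\sqrt\zeta\big),
\]
which proves the second claim. For the first, cut $f$ and $g$ into unit cubes. Use $\beta\le\sqrt u$ for pairs of cubes closer than $R/2$, and the last bound for the others. The total weight of the latter, including the factor $(1+r)^s$, is $O(1/R)$. $\square$

{\it Proof of Theorem 1.} Let $\eta(y)$ increase from zero at $y\le1$ to one at $y\ge2$, with $\eta$ and $\sqrt{1-\eta^2}$ smooth. For a large power of two $\lambda_1\le L$ write
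\begin{equation}
\xi_-=\hat h^2+\phi^2+\sum_{\lambda_1\le\lambda\le L}\lambda^{-1}\varphi_\lambda^2,
\label{dyadic}
\end{equation}
where $\lambda$ runs over powers of two and
\[
\phi^2=\xi_-\eta(\lambda_1\xi_-)^2-\hat h^2,\qquad
\varphi_\lambda^2=\lambda\xi_-\big[\eta(2\lambda\xi_-)^2-\eta(\lambda\xi_-)^2\big]\quad(\lambda<L),\qquad
\varphi_L^2=L\xi_-\big[1-\eta(L\xi_-)^2\big].
\]
Since $\xi_-\ge2$ on the support of $\hat h$, the function $\phi\ge\hat h$ is smooth and compactly supported, and $\|\check\phi\|\ge1$. Since $\nabla\xi\ne0$ on the Fermi surface, $\varphi_\lambda$ obeys the support and difference conditions of scale $\lambda$. For $\lambda=L$ the difference conditions follow from boundedness alone.

The first two terms of (\ref{dyadic}) are controlled by Lemma 3, because
\begin{equation}
\langle1-n(h)\rangle=\zeta-\tfrac12\|b(h,h)\Psi\|^2,\qquad
\|\check\phi\|^2-\langle n(\check\phi)\rangle\ge-\frac{\|b(\check\phi,\check\phi)\Psi\|^2}{4\|\check\phi\|^2}.
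\label{deep}
\end{equation}

For the remaining terms choose finitely many points $p$ on the Fermi surface and smooth functions $\vartheta_p$, supported in $|k-p|_\infty\le1$, with $\sum_p\vartheta_p^2=1$ near that surface. Let $h^p$ have Fourier transform $\hat h(k-p)$. Its integer translates are orthonormal and orthogonal to all $h_x$. For fixed $p$, the operators $c_x=c(h^p_x)$ are lattice fermions. Their momentum modes coincide with the original ones on the support of $\vartheta_p$.

For integer $x$, let $\mathbf s_x$ equal $\mathbf S(x)$ when $h_x$ is singly occupied. On the span of the empty and doubly occupied states let it act as a spin $1/2$ as well (the pseudospin \cite{YZ}). These operators are even in the fermion fields, so they commute with the $c_y$ and with each other at different sites.

When the orbitals $h_x$ involved are singly occupied, $Q_{xy}=b^\dagger b(h_x,h_y)$ and $c_x^\dagger Q_xc_x=b^\dagger b(h_x^p,h_x)$. Otherwise both operators are at most $2$. The integrand of $W$ is bounded in the same way. So Lemma 3 gives
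\begin{equation}
w\le C(u+\zeta),\qquad L^{-d}\langle W\rangle\le C(u+\zeta).
\label{wbound}
\end{equation}

Apply the Proposition to each $\vartheta_p\varphi_\lambda$, and sum over $p$ and $\lambda$. Together with (\ref{deep}) and (\ref{wbound}) this yields
\[
L^{-d}\sum_k\xi_-(1-\langle n_k\rangle)\ge\zeta-C(\lambda_1)\,(u+\zeta/R^2)-C\lambda_1^{-1/100}(u+\zeta),
\]
where the last constant does not depend on $\lambda_1$. Choose first $\lambda_1$ and then $R\ge\lambda_1$ large. We obtain
\begin{equation}
L^{-d}\sum_k\xi_-(1-\langle n_k\rangle)\ge\tfrac12\zeta-Cu .
\label{key}
\end{equation}
By (\ref{u}), for large $v_*$ we have $\frac12\langle V\rangle L^{-d}\ge(C+1)u$. Now (\ref{split}), (\ref{key}) and (\ref{wbound}) give (\ref{main}).

The polarized Fermi seas have energy $E_0$, so they are ground states. Conversely, the same estimates show that the translation average of any ground state has $u=\zeta=0$. By Lemma 3 the state contains no singlet pair. Its spin is therefore $N/2$, and its kinetic energy is $E_0$. $\square$

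\bigskip
{\it Application to the Hubbard model.}
The derivation of (\ref{key}) did not use a fixed particle number. It used three properties of $\xi$: smoothness, $\nabla\xi\ne0$ on the Fermi surface, and a Fermi sea containing the ball of radius $10\sqrt d$, with $\xi_-\ge2$ on the support of $\hat h$. For the cosine band the first two hold uniformly for Fermi levels $\mu\in I$. The third holds when the unit of length is a fixed large power of two of lattice spacings and the unit of energy is small enough. With space integrals read as sums, (\ref{key}) then holds for the fermions $c(a_x)$ and a sufficiently large $R$. Here $L^du$ is a fixed multiple of $\sum_{|x-y|\le R}\|b(a_x,a_y)\Psi\|^2$.

{\it Proof of Theorem 2.} Let $\Pi$ project on the span of the $a_x$, and let $\delta_z$ be the orbital of site $z$. Then $\Pi\delta_x=\alpha_Ra_x$ and $\Pi\delta_{(xy)_\pm}=\alpha_R(a_x\pm a_y)$. With $b_z=b(\Pi\delta_z,\Pi\delta_z)$ we have
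\[
\alpha_R^2\,b(a_x,a_x)=b_x,\qquad4\alpha_R^2\,b(a_x,a_y)=b_{(xy)_+}-b_{(xy)_-},\qquad
b_z=b(\delta_z,\delta_z)-b\big((1-\Pi)\delta_z,(1+\Pi)\delta_z\big).
\]
Moreover $b^\dagger b(\delta_z,\delta_z)=4n_{z\uparrow}n_{z\downarrow}$, $b^\dagger b(f,g)\le2\|g\|^2n(f)$ and $\sum_zn((1-\Pi)\delta_z)=N_\perp$. Hence
\[
\sum_{|x-y|\le R}b^\dagger b(a_x,a_y)\le C_R\Big(N_\perp+\sum_zn_{z\uparrow}n_{z\downarrow}\Big).
\]
Identity (\ref{split}) holds for (\ref{hub}) with $V$ replaced by $(\Delta-\mu)N_\perp+U\sum_zn_{z\uparrow}n_{z\downarrow}$. For $U,\Delta\ge Ct$, half of this term absorbs the term $Cu$ in (\ref{key}). So $H\ge E_0$, and the polarized seas attain this value. Any ground state has $N_\perp=0$ and $u=\zeta=0$, and by Lemma 3 its spin is $N/2$. $\square$

\bigskip
{\it Conclusion}

The search for the Stoner transition in cold atomic gases \cite{Jo} was frustrated by the formation of molecules \cite{Sanner}. The resonant interaction used there has a bound state and a range far below the particle spacing. The potentials treated here are purely repulsive, and their range is a fixed multiple of that spacing. Some lower bound on $k_FR$ is necessary \cite{LSS}. The constants in our proof are large, and we have not tried to optimize them.

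The theorems concern the saturated state at zero temperature, with no interaction between triplet pairs. They do not cover the weakly polarized liquid for which the formulas of Ref.~\cite{Mineev} were derived, and they do not give the value of the spin wave damping. They do show that the instability reported there is not a general property of isotropic itinerant ferromagnets: {\it a bounded repulsion of finite range can make an isotropic Fermi gas ferromagnetic, and this state is stable against transverse inhomogeneous deviations of magnetization.}

For metals, Theorem 2 shows that a finite on-site repulsion, with suitably chosen finite range hopping, is enough for the electrons of one partly filled band to have both a Fermi surface and a saturated magnetic moment.

\end{document}
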